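# Entropy, Fisher information and heat flow without curvature bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every complete doubling metric measure space with a 2-Poincaré inequality, we prove that the squared Wasserstein slope of the entropy equals the Fisher information, and that the heat flow is the unique gradient flow of the entropy. The main tool is an HWI inequality that needs no curvature bound. The chain rule for the entropy holds even when the measure is not doubling. This settles the two problems left open by Casteras, Monsaingeon and Santambrogio for sticky-reflecting diffusion. Their dissipation gives a strong upper gradient, and the diffusion is the unique gradient flow, but their conjectured formula for the slope is false.

## 1. Introduction

### 1.1 The problem

Let $(X,d)$ be a complete separable metric space. Let $m$ be a Borel measure, positive and finite on balls, with $\int e^{-c_0d(x_0,\cdot)^2}dm<\infty$ for some $c_0>0$. Let $(\mathcal P_2,W)$ be the quadratic Wasserstein space. Write $|\nabla u|$ for the minimal relaxed gradient of $u\in W^{1,2}$. The *heat flow* $H_t$ is the $L^2$-gradient flow of $\frac12\int|\nabla u|^2dm$.

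For $\rho=fm\in\mathcal P_2$ put
$$
\operatorname{Ent}(\rho)=\int f\log f\,dm,\qquad F(\rho)=4\int|\nabla\sqrt f|^2dm,\qquad
|\partial\operatorname{Ent}|(\rho)=\limsup_{\nu\to\rho}\frac{(\operatorname{Ent}(\rho)-\operatorname{Ent}(\nu))_+}{W(\rho,\nu)} .
$$
We set $\operatorname{Ent}=F=\infty$ if $\rho\not\ll m$, and $F=\infty$ if $\sqrt f\notin W^{1,2}$. The slope is infinite where the entropy is infinite.

A locally absolutely continuous curve $(\rho_t)_{t\ge0}$ with $\operatorname{Ent}(\rho_0)<\infty$ is a *gradient flow with dissipation $G$* if
$$
\operatorname{Ent}(\rho_T)+\frac12\int_0^T\big(|\dot\rho_t|^2+G(\rho_t)\big)dt\le \operatorname{Ent}(\rho_0)\qquad\text{for all }T>0. \tag{1.1}
$$
When $G=|\partial\operatorname{Ent}|^2$ we simply say *gradient flow*. In its complete form, the picture of Jordan, Kinderlehrer and Otto [JKO] consists of three statements.

**(I) Slope identity.** $|\partial\operatorname{Ent}|^2=F$ on all of $\mathcal P_2$.

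**(II) Chain rule.** $\sqrt F$ is a strong upper gradient of the entropy. That is, let $(\rho_t)_{t\in[0,T]}$ be absolutely continuous, with finite entropy at one time and $\int_0^T\sqrt{F(\rho_t)}|\dot\rho_t|dt<\infty$. Then the entropy is finite at all times, and
$$
|\operatorname{Ent}(\rho_{t_1})-\operatorname{Ent}(\rho_{t_0})|\le\int_{t_0}^{t_1}\sqrt{F(\rho_t)}\,|\dot\rho_t|\,dt\qquad(0\le t_0\le t_1\le T).
$$

**(III) Identification.** For every $f_0m\in\mathcal P_2$ of finite entropy, $(H_tf_0)m$ is the unique gradient flow starting from $f_0m$.

### 1.2 Previous results

Ambrosio, Gigli and Savaré [AGS2], building on [G], proved (I)–(III) under the curvature condition $CD(K,\infty)$. In general spaces they proved that $F\le|\partial\operatorname{Ent}|^2$, and that (I) is equivalent to lower semicontinuity of the slope. They name Carnot groups as spaces where this semicontinuity was not available.

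Beyond curvature bounds, results have been obtained one class at a time.

- Juillet [J] proved (III) for Heisenberg groups, and Ambrosio and Stefani [AS] for Carnot groups. They use the group structure and heat kernel estimates.
- Erbar, Forkert, Maas and Mugnolo [EFMM] established the gradient flow structure on metric graphs.
- Lierl and Sturm [LS] treated non-convex domains with controlled boundary curvature, by conformal convexification. Casteras, Flaim and Monsaingeon [CFM] gave a direct proof of (II) on smooth compact manifolds with boundary.
- For sticky-reflecting diffusion, Casteras, Monsaingeon and Santambrogio [CMS] constructed solutions satisfying (1.1) with $G=F$. They conjectured (I) and left (II) open.

To my knowledge, (I) was open even for the Heisenberg group and for Lipschitz domains.

### 1.3 New results

Let $V(x,r)=m(B(x,r))$ and $\operatorname{lip}v(x)=\limsup_{y\to x}|v(y)-v(x)|/d(x,y)$. Let $v_B$ be the mean of $v$ on $B$. Fix $r_0\in(0,\infty]$. Each condition below is required for all $x$ and all finite $r\in(0,r_0]$, with fixed constants and $\lambda\ge1$.

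- **(P)** $\int_{B(x,r)}|v-v_{B(x,r)}|^2dm\le C_Pr^2\int_{B(x,\lambda r)}(\operatorname{lip}v)^2dm$ for all Lipschitz $v$.
- **(D)** $V(x,R)\le e^{\kappa R/r}V(x,r)$ for all $R\ge r$.
- **(M)** $B(x,2r)$ can be covered by $N$ balls of radius $r$.

For $r_0=\infty$, (D) says exactly that $m$ is doubling. It holds with some $r_0<\infty$ on uniformly locally doubling length spaces. It implies (M) by the usual volume count.

Conditions (D) and (P) hold with $r_0=\infty$ on every *PI space*, meaning a complete doubling space with a weak $(1,2)$-Poincaré inequality [HK]. Examples are Carnot groups, compact connected sub-Riemannian manifolds, closures of bounded Lipschitz domains, and $\mathbb R^n$ with an $A_2$ weight. Unlike curvature bounds, the conditions survive bi-Lipschitz changes of the distance and multiplication of $m$ by any measurable function bounded above and away from zero.

**Theorem A.** *Assume (D) and (P). Then (I), (II) and (III) hold, and the slope of the entropy is lower semicontinuous. Moreover there is $C=C(\kappa,C_P,\lambda)$ such that, for all $\rho,\nu\in\mathcal P_2$ and finite $r\in(0,r_0]$,*
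$$
\operatorname{Ent}(\rho)\le\operatorname{Ent}(\nu)+C\Big(r^2F(\rho)+\frac{W^2(\rho,\nu)}{r^2}+\frac{r^4}{r_0^4}\Big). \tag{1.2}
$$
*In particular, on every PI space, whenever $F(\rho)<\infty$,*
$$
\operatorname{Ent}(\rho)\le\operatorname{Ent}(\nu)+2C\sqrt{F(\rho)}\;W(\rho,\nu). \tag{1.3}
$$

Up to the constant, (1.3) is the HWI inequality that Otto and Villani [OV] derived from nonnegative curvature.

**Theorem B.** *Assume only (M) and (P). Then:*

1. *$F$ is lower semicontinuous and (II) holds.*
2. *From every datum of finite entropy, the heat flow is the unique gradient flow with dissipation $F$. It gives equality in (1.1).*
3. *$|\partial\operatorname{Ent}|^2(fm)=F(fm)$ whenever $f$ is bounded above and away from zero.*

We now describe the sticky model. Let $\Omega\subset\mathbb R^n$, $n\ge2$, be bounded, connected and smooth, with boundary $\Gamma$. Convexity is not needed. Take
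$$
X=\overline\Omega,\qquad m=\mathcal L^n|_\Omega+\mathcal H^{n-1}|_\Gamma .
$$
This measure is not doubling. For $a>0$, the interior and boundary densities $\omega=f|_\Omega$ and $\gamma=f|_\Gamma$ evolve by
$$
\partial_t\omega=\Delta\omega\ \text{ in }\Omega,\qquad \omega=\gamma\ \text{ and }\ \partial_t\gamma=a\Delta_\Gamma\gamma-\partial_\nu\omega\ \text{ on }\Gamma. \tag{1.4}
$$

Let $D$ be the full gradient in $\Omega$ and the tangential gradient on $\Gamma$. Let $A=1$ in $\Omega$ and $A=a$ on $\Gamma$. Put
$$
\mathcal V=\{u:\ u|_\Omega\in H^1(\Omega),\ u|_\Gamma=\operatorname{tr}(u|_\Omega)\in H^1(\Gamma)\},\qquad Q(u)=\int A|Du|^2dm,
$$
with $Q=\infty$ outside $\mathcal V$. The solution of (1.4) is given by the semigroup of the Dirichlet form $Q$. The dissipation is $\mathcal D_a(fm)=4Q(\sqrt f)$.

For $a\ge1$, let $d_a$ be the distance on $\overline\Omega$ with length element $A^{-1/2}|dx|$, as in [BMRR]. For $a=1$ and convex $\Omega$, this is exactly the setting of [CMS].

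**Theorem C.** *In parts 1–3, let $a\ge1$ and $d=d_a$.*

1. *$F=\mathcal D_a$, and (II) holds. From every datum of finite entropy, the solution of (1.4) is the unique gradient flow, both for the true slope and for the dissipation $\mathcal D_a$.*
2. *$|\partial\operatorname{Ent}|^2=\mathcal D_a$ at densities bounded above and away from zero, and $\mathcal D_a$ is the lower semicontinuous envelope of $|\partial\operatorname{Ent}|^2$.*
3. *There is a density $f\in C^1(\overline\Omega)$ with $\mathcal D_a(fm)<\infty$ and $|\partial\operatorname{Ent}|(fm)=\infty$. Thus [CMS, Conjecture 2] fails on every smooth domain.*
4. *Let $a>0$ be arbitrary. Let $\rho_t=f_tm$ be a narrowly continuous curve of probability measures solving $\partial_t\rho+\operatorname{div}(\rho \mathbf v)=0$ in $\mathbb R^n$, with $\mathbf v$ tangential on $\Gamma$. Suppose that $\operatorname{Ent}(\rho_0)$, $\int_0^T\!\int|\mathbf v|^2d\rho_t\,dt$ and $\int_0^T\mathcal D_a(\rho_t)dt$ are finite. Then*
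$$
\operatorname{Ent}(\rho_T)-\operatorname{Ent}(\rho_0)+\frac12\int_0^T\!\Big(\int\frac{|\mathbf v|^2}{A}d\rho_t+\mathcal D_a(\rho_t)\Big)dt=\frac12\int_0^T\!\!\int\frac{|\mathbf v+AD\log f|^2}{A}d\rho_t\,dt. \tag{1.5}
$$

The right side of (1.5) vanishes exactly when $f\mathbf v=-ADf$, which turns the continuity equation into the weak form of (1.4). This makes rigorous the gradient structure derived formally in [BMRR], including the range $a<1$.

Neither hypothesis of Theorem A can be dropped. Theorem C(3) shows that (I) can fail without doubling. Section 8 gives a doubling space with a $p$-Poincaré inequality for every $p>2$ on which (I) and (II) both fail.

**Idea of the proof.** We prove (1.2) by testing the entropy with the logarithm of a smoothed density. This bounds the slope by a constant times $\sqrt F$. The constant depends only on small-scale geometry, so the same bound holds for all measures $e^\phi m$ with $\phi$ bounded and Lipschitz. Choosing $\phi$ close to $\log f$ then reduces the constant to $1$.

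## 2. Preliminaries

Write $\|\cdot\|$ for the norm of $L^2(m)$. We use the following facts from [AGS2], valid in every space as in §1.1.

**(S1)** [AGS2, §§4, 6] The space $W^{1,2}$ is Banach, and $\|\nabla u\|$ is $L^2$-lower semicontinuous. The gradient $|\nabla u|$ is subadditive, obeys the Leibniz and chain rule inequalities, and vanishes a.e. on level sets. It is unchanged if $m$ is multiplied by a function bounded above and away from zero.

A locally Lipschitz $v$ with $v,\operatorname{lip}v\in L^2$ lies in $W^{1,2}$, with $|\nabla v|\le\operatorname{lip}v$. Every $u\in W^{1,2}$ is an $L^2$-limit of Lipschitz functions $v_j$ with $\operatorname{lip}v_j\to|\nabla u|$ in $L^2$. Hence (P) extends to $W^{1,2}$, with $|\nabla u|$ on the right.

**(S2)** [AGS2, Lemma 4.10, §7.1, Theorem 7.4] The entropy is lower semicontinuous on $\mathcal P_2$, and $\operatorname{Ent}(\rho)\ge-C-c_0\int d(x_0,\cdot)^2d\rho$. The functional $F$ is convex, and $F\le|\partial\operatorname{Ent}|^2$.

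**(S3)** [AGS2, §4, Lemma 6.1] The heat flow is homogeneous, preserves order and mass, and is an $L^1$-contraction. It therefore extends to $L^1$. If $f_0\in L^2$ and $f_0m\in\mathcal P_2$, then $(H_tf_0)m$ is a gradient flow with dissipation $F$.

### Discrete convolution

Assume (M) and (P), and let $r\le r_1:=\min(1,r_0)/(3\lambda)$. Take a maximal $r$-separated set $\{x_i\}$ and put $B_i=B(x_i,3r)$. By (M), the balls $B(x_i,3\lambda r)$ have bounded overlap. Normalizing the functions $\min\{1,(2-d(\cdot,x_i)/r)_+\}$ gives a partition of unity $\{\theta_i\}$. Each $\theta_i$ is $C/r$-Lipschitz and vanishes outside $B(x_i,2r)$.

For $z\in W^{1,2}$ define
$$
R_r[z]=\sum_i1_{B_i}|z-z_{B_i}|,\qquad N_r(z)^2=r^{-2}\sum_i\int_{B_i}|z-z_{B_i}|^2dm,\qquad S_rz=\sum_i\theta_iz_{B_i}.
$$
Bounded overlap and (P) give
$$
r^{-1}\|R_r[z]\|\le CN_r(z)\le C'\|\nabla z\|. \tag{2.1}
$$
Since $S_rz(y)-z(x)=\sum_i\theta_i(y)(z_{B_i}-z(x))$, we also have
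$$
|S_rz-z|\le R_r[z],\qquad \operatorname{lip}S_rz\le CR_r[z]/r. \tag{2.2}
$$

**Lemma 1.** *Assume (M) and (P).*

*(a) For each $u\in W^{1,2}$ there are Lipschitz functions $v_j\to u$ in $W^{1,2}$ with $\operatorname{lip}v_j\to|\nabla u|$ in $L^2$. If $0\le u\le M$, we may take $0\le v_j\le M$.*

*(b) $F$ is lower semicontinuous on $\mathcal P_2$.*

*Proof.* (a) The argument follows [ACD]. By (2.1), (2.2) and lower semicontinuity, $\|\nabla z\|\le C\liminf_{r\to0}N_r(z)$. So an ultrafilter limit of the quadratic forms $\|z\|^2+N_r(z)^2$, as $r\to0$, defines an equivalent Hilbert norm. Hence $W^{1,2}$ is reflexive.

The sequence in (S1), truncated to $[0,M]$ if required, therefore converges weakly in $W^{1,2}$. By Mazur's lemma, convex combinations $v_j$ of its tails converge strongly. We have $|\nabla v_j|\le\operatorname{lip}v_j\le g_j$, where $g_j$ is the same convex combination of the original local Lipschitz constants. Both outer terms tend to $|\nabla u|$ in $L^2$.

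(b) Let $u_j^2m\to\rho$, with $u_j\ge0$ and $\|\nabla u_j\|$ bounded. By tightness, the $u_j$ are uniformly small in $L^2$ outside a suitable compact set $K$. Also $\|u_j-S_ru_j\|\le Cr$, and for fixed $r$ the functions $1_KS_ru_j$ are bounded in a finite-dimensional space. So $(u_j)$ is precompact in $L^2$. Any limit $u$ satisfies $\rho=u^2m$, and (S1) applies. ∎

**Lemma 2.** *Let $v$ be $L$-Lipschitz and let $q\ge0$ be bounded and Borel. For optimal plans $\pi$ from $\rho$ to $\nu$,*
$$
\limsup_{\nu\to\rho}\frac1{W(\rho,\nu)}\int q(x)|v(x)-v(y)|\,d\pi\le\|q\operatorname{lip}v\|_{L^2(\rho)} .
$$

*Proof.* Let $\ell_\delta(x)=\sup_{0<d(x,y)<\delta}|v(x)-v(y)|/d(x,y)$. Splitting at $d(x,y)=\delta$ bounds the integral by $W\|q\ell_\delta\|_{L^2(\rho)}+L\|q\|_\infty W^2/\delta$. Divide by $W$, let $W\to0$, and then let $\delta\to0$. ∎

## 3. The HWI inequality

Assume (D) and (P). We prove (1.2). In this section all constants depend only on $\kappa,C_P,\lambda$, and **not on $r_0$**. We may assume $\rho=u^2m$ with $0\le u\in W^{1,2}$.

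Put $b=6\kappa\lambda+1$. For $r\le r_0$ define
$$
Z_r(x)=\int e^{-bd(x,y)/r}dm(y),\qquad p_r(x,y)=\frac{e^{-bd(x,y)/r}}{Z_r(x)},
$$
$$
u_r(x)=\int p_r(x,y)u(y)\,dm(y),\qquad O_r(x)=\int p_r(x,y)|u(y)-u(x)|\,dm(y).
$$
Then $u_r>0$ and $|u-u_r|\le O_r$. From (D) and
$$
e^{-bd/r}\le e^b\sum_{j\ge1}e^{-bj}1_{\{d<jr\}} \tag{3.1}
$$
we get $e^{-b}V(x,r)\le Z_r(x)\le e^bV(x,r)$. Together with the triangle inequality, this gives
$$
p_r(y,\cdot)\le e^{2bd(x,y)/r}p_r(x,\cdot),\qquad p_{r/2}\le Kp_r,\quad K:=e^{2b+2\kappa}. \tag{3.2}
$$

**Step 1: oscillation.** We claim that
$$
\|O_r\|^2\le C\big(r^2F(\rho)+r^4/r_0^4\big). \tag{3.3}
$$
By Jensen's inequality and (3.1), $\|O_r\|^2\le e^{2b}\sum_je^{-bj}I_j$, where
$$
I_j=\iint_{d(x,y)<jr}\frac{|u(x)-u(y)|^2}{V(x,r)}\,dm(x)\,dm(y).
$$
Insert the factor $1=V(x,r)^{-1}\int_{B(x,r)}dm(z)$ and put $s=2jr$. For $z\in B(x,r)$ we have $x,y\in B(z,s)$ and $V(z,r)\le e^{2\kappa}V(x,r)$. Since also $V(z,s)\le e^{2\kappa j}V(z,r)$,
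$$
I_j\le Ce^{2\kappa j}\int\frac1{V(z,r)}\int_{B(z,s)}|u-u_{B(z,s)}|^2dm\;dm(z).
$$
The inner integral is at most
$$
\int_{B(z,\lambda s)}\big(C_Ps^2|\nabla u|^2+(s/r_0)^4u^2\big)dm .
$$
This follows from (P) if $s\le r_0$, and is trivial otherwise.

For $z\in B(y,\lambda s)$ we have $V(y,\lambda s)\le V(z,2\lambda s)\le e^{4\kappa\lambda j}V(z,r)$. Hence $\int_{B(y,\lambda s)}V(z,r)^{-1}dm(z)\le e^{4\kappa\lambda j}$. By Fubini's theorem,
$$
I_j\le Cj^4e^{6\kappa\lambda j}\big(r^2F(\rho)+r^4/r_0^4\big).
$$
The choice of $b$ makes the series converge, which proves (3.3).

**Step 2: relative entropy.** Let $h(s,t)=s\log(s/t)-s+t\ge0$. For numbers $\xi\ge0$ and $0<w'\le Kw$,
$$
h(\xi^2,w^2)\le h(\xi^2,w'^2)+C(\xi-w)^2. \tag{3.4}
$$
Indeed, if $\xi\le2w$, then $h(\xi^2,w^2)\le(\xi^2-w^2)^2/w^2\le9(\xi-w)^2$. If $\xi>2w$, then
$$
h(\xi^2,w^2)-h(\xi^2,w'^2)\le2\xi^2\log K+w^2\le4(2\log K+1)(\xi-w)^2 .
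$$

By (3.2), we may apply (3.4) with $\xi=u$, $w=u_{2^{-j}r}$ and $w'=u_{2^{-j-1}r}$. By (3.3), $\sum_j\|u-u_{2^{-j}r}\|^2<\infty$. So $u_{2^{-j}r}\to u$ a.e., and hence $h(u^2,u_{2^{-j}r}^2)\to0$ a.e. Telescoping pointwise and then integrating gives
$$
\int h(u^2,u_r^2)\,dm\le C\sum_{j\ge0}\|O_{2^{-j}r}\|^2\le C\big(r^2F(\rho)+r^4/r_0^4\big). \tag{3.5}
$$

**Step 3: transport.** Let $\psi=2\log u_r$. By (3.2), $\psi$ is $4b/r$-Lipschitz. If $d=d(x,y)\le r$, then (3.2) gives
$$
|u_r(y)-u_r(x)|=\Big|\int\big(p_r(y,z)-p_r(x,z)\big)\big(u(z)-u(x)\big)dm(z)\Big|\le C\frac dr\,O_r(x).
$$
Here $u_r(x)$ and $u_r(y)$ are comparable, so $u_r(x)|\psi(x)-\psi(y)|\le C(d/r)O_r(x)$. Using $u\le u_r+O_r$ and the Lipschitz bound on $\psi$, we obtain
$$
u(x)\,|\psi(x)-\psi(y)|\le C\frac dr\,O_r(x)\qquad(d\le r).
$$
If $d>r$, then $|\psi(x)-\psi(y)|\le4bd^2/r^2$.

Integrate against an optimal plan from $\rho=u^2m$ to $\nu$. With $W=W(\rho,\nu)$, the Cauchy–Schwarz inequality gives
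$$
\int\psi\,d(\rho-\nu)\le C\frac Wr\|O_r\|+4b\frac{W^2}{r^2}\le C\Big(\|O_r\|^2+\frac{W^2}{r^2}\Big). \tag{3.6}
$$

**Conclusion.** The function $e^\psi=u_r^2$ is integrable. For every $gm\in\mathcal P_2$,
$$
\operatorname{Ent}(gm)=\int h(g,e^\psi)\,dm+\int\psi g\,dm+1-\int e^\psi dm .
$$
By (3.5), this shows that $\operatorname{Ent}(\rho)<\infty$. Since $h\ge0$, it also gives
$$
\operatorname{Ent}(\rho)-\operatorname{Ent}(\nu)\le\int h(u^2,u_r^2)\,dm+\int\psi\,d(\rho-\nu).
$$
Now (3.3), (3.5) and (3.6) prove (1.2). When $r_0=\infty$, optimizing in $r$ gives (1.3). ∎

For any $r_0$, take $r^2=W/\vartheta$ in (1.2), let $W\to0$, and then optimize over $\vartheta>0$. The term containing $r_0$ disappears, leaving
$$
|\partial\operatorname{Ent}|\le2C(\kappa,C_P,\lambda)\sqrt F. \tag{3.7}
$$

## 4. The slope identity

Assume (D) and (P). We prove (I). By (S2), it suffices to show $|\partial\operatorname{Ent}|^2(\rho)\le F(\rho)$ for $\rho=u^2m$ with $0\le u\in W^{1,2}$.

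**Step 1: change of reference measure.** Let $\phi$ be bounded and $L$-Lipschitz, and put $m'=e^\phi m$. On $B(x,R)$, the weight is within a factor $e^{LR}$ of $e^{\phi(x)}$. Therefore $m'$ satisfies (D) and (P) with
$$
r_0'=\min(r_0,1/L),\qquad\kappa'=\kappa+2,\qquad C_P'=e^{1+\lambda}C_P,\qquad\lambda'=\lambda .
$$
Only $r_0'$ depends on $\phi$. So (3.7) holds for $m'$ with a constant $C_*$ independent of $\phi$. Since $\operatorname{Ent}(\nu)=\operatorname{Ent}_{m'}(\nu)+\int\phi\,d\nu$, Lemma 2 gives
$$
|\partial\operatorname{Ent}|(\rho)\le\|\operatorname{lip}\phi\|_{L^2(\rho)}+C_*\sqrt{F_{m'}(\rho)}. \tag{4.1}
$$

**Step 2: bounded densities.** Suppose $u\le M$, and take $0\le v_j\le M$ from Lemma 1. Fix $\varepsilon>0$ and use (4.1) with $\phi=2\log(v_j+\varepsilon)$. The square root of $d\rho/dm'$ is
$$
\frac u{v_j+\varepsilon}=\frac{u-v_j}{v_j+\varepsilon}+\frac{v_j}{v_j+\varepsilon}.
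$$
By the calculus rules in (S1),
$$
\frac12|\partial\operatorname{Ent}|(\rho)\le\Big\|\frac{u\operatorname{lip}v_j}{v_j+\varepsilon}\Big\|+C_*\|\nabla(u-v_j)\|+C_*\Big\|\frac{|u-v_j|+\varepsilon}{v_j+\varepsilon}\operatorname{lip}v_j\Big\|.
$$
The factors multiplying $\operatorname{lip}v_j$ are bounded uniformly in $j$ and converge a.e. along a subsequence. Letting $j\to\infty$,
$$
\frac12|\partial\operatorname{Ent}|(\rho)\le\|\nabla u\|+C_*\Big\|\frac{\varepsilon}{u+\varepsilon}|\nabla u|\Big\|.
$$
The last term tends to $0$ with $\varepsilon$, because $|\nabla u|=0$ a.e. on $\{u=0\}$. This proves (I) for bounded densities.

**Step 3: general densities.** We use the convexity of the squared slope, due to Gigli ([G]; [AGS2, §7.3]). We recall the proof.

Let $\rho=\alpha_1\rho_1+\alpha_2\rho_2$ be a convex combination, and let $\nu$ have finite entropy. Push $\rho_i$ through the Markov kernel of an optimal plan from $\rho$ to $\nu$, obtaining $\nu_i$. Then $\sum\alpha_iW^2(\rho_i,\nu_i)\le W^2(\rho,\nu)$. The data processing inequality gives
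$$
\sum\alpha_i\operatorname{Ent}(\rho_i)-\operatorname{Ent}(\rho)=\sum\alpha_i\mathrm{KL}(\rho_i|\rho)\ge\sum\alpha_i\mathrm{KL}(\nu_i|\nu)=\sum\alpha_i\operatorname{Ent}(\nu_i)-\operatorname{Ent}(\nu).
$$
Rearranging and applying Cauchy–Schwarz yields $|\partial\operatorname{Ent}|^2(\rho)\le\sum\alpha_i|\partial\operatorname{Ent}|^2(\rho_i)$.

Now split $f=u^2$ as $f_1+f_2$, where
$$
f_1=\frac{Mf}{M+f},\qquad f_2=\frac{f^2}{M+f},
$$
and write $f_im=\alpha_i\rho_i$. The chain rule gives
$$
|\nabla\sqrt{f_1}|\le|\nabla u|,\qquad|\nabla\sqrt{f_2}|\le\frac{2u}{\sqrt{M+u^2}}|\nabla u| .
$$
Apply Step 2 to $\rho_1$ and (3.7) to $\rho_2$. This gives
$$
|\partial\operatorname{Ent}|^2(\rho)\le F(\rho)+C\int\frac{u^2}{M+u^2}|\nabla u|^2dm .
$$
Letting $M\to\infty$ proves (I). ∎

## 5. The chain rule without doubling

Assume (M) and (P). We prove parts 1 and 3 of Theorem B. The slope identity can now fail, but the upper bound on the slope survives for truncated entropies.

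For $k\ge1$ choose a smooth odd function $T_k$ with $0\le T_k'\le1$, equal to the identity on $[-k,k]$ and constant on $[k+1,\infty)$. For $fm\in\mathcal P_2$ define
$$
\beta_k(s)=\int_0^sT_k(\log t)\,dt,\qquad E_k(fm)=\int\beta_k(f)\,dm .
$$
Then $|E_k|\le k+1$, and
$$
E_k(fm)\to\operatorname{Ent}(fm)-1\qquad\text{as }k\to\infty. \tag{5.1}
$$
To see this, split $T_k(\log t)$ into its positive and negative parts. These are bounded by, and converge to, those of $\log t$. For the positive part use Fatou's lemma. For the negative part use dominated convergence, with the integrable bound $f+(f\log f)_-$.

Fix $k$. Constants may now depend on $k$. Put $\chi(s)=\beta_k'(s^2)=T_k(2\log s)$ for $s>0$, and extend $\chi$ continuously by a constant to $s\le0$. Then $\chi$ is smooth, $\chi'$ has compact support, and $0\le s\chi'(s)\le2$. For $s,t\ge0$ and $c\in\mathbb R$,
$$
s\,|\chi(s)-\chi(c)|\le C|s-c|, \tag{5.2}
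$$
$$
\beta_k(s^2)-\beta_k(t)\le\chi(c)(s^2-t)+C(s-c)^2. \tag{5.3}
$$

For (5.2), choose $M$ so that $\chi$ is constant on $[M,\infty)$. If $s\le2M$, use that $\chi$ is Lipschitz. If $s>2M$, the left side vanishes unless $c<M$, and in that case $s\le2|s-c|$.

For (5.3), we may replace $c$ by $c_+$. By convexity of $\beta_k$,
$$
\beta_k(s^2)-\beta_k(t)-\chi(c)(s^2-t)\le(\chi(s)-\chi(c))(s+c)(s-c).
$$
Now apply (5.2) to both $(s,c)$ and $(c,s)$.

**Lemma 3.** *The functional $E_k$ is lower semicontinuous on $\{\nu\in\mathcal P_2:\nu\ll m\}$. If $F(\rho)<\infty$, then for $\nu$ in this set,*
$$
E_k(\rho)-E_k(\nu)\le C\big(1+\sqrt{F(\rho)}\big)W(\rho,\nu), \tag{5.4}
$$
$$
\limsup_{\nu\to\rho}\frac{E_k(\rho)-E_k(\nu)}{W(\rho,\nu)}\le\sqrt{F(\rho)}. \tag{5.5}
$$

*Proof.* Write $\rho=u^2m$ and $\nu=gm$. For Lipschitz $v\in L^2$, (5.3) gives
$$
E_k(\rho)-E_k(\nu)\le\int\chi(v)\,d(\rho-\nu)+C\|u-v\|^2 .
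$$
Such $v$ are dense in $L^2$, so $E_k$ is lower semicontinuous.

Now let $u\in W^{1,2}$, and let $v\in W^{1,2}$ be $L$-Lipschitz. For $r\le r_1$ put
$$
z=u-v,\qquad z_i=z_{B_i},\qquad R=R_r[z],\qquad\psi=\sum_i\theta_i\,\chi(v+z_i).
$$
Apply (5.3) with $s=u$, $t=g$ and $c=v+z_i$. Multiply by $\theta_i$, sum and integrate:
$$
E_k(\rho)-E_k(\nu)\le\int\psi\,d(\rho-\nu)+C\|R\|^2. \tag{5.6}
$$

Let $d=d(x,y)$. If $d\ge r$, then $|\psi(x)-\psi(y)|\le Cd^2/r^2$, since $\psi$ is bounded. If $d<r$, write
$$
\begin{aligned}
\psi(x)-\psi(y)={}&\sum_i\big(\theta_i(x)-\theta_i(y)\big)\big[\chi(v(x)+z_i)-\chi(u(x))\big]\\
&+\sum_i\theta_i(y)\big[\chi(v(x)+z_i)-\chi(v(y)+z_i)\big].
\end{aligned}
$$
Only indices with $x\in B_i$ contribute. By (5.2), the first sum is at most $C(d/r)R(x)/u(x)$ wherever $u(x)>0$. In the second sum, all arguments of $\chi$ lie within $R(x)+Lr$ of $u(x)$. So the second sum is at most
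$$
\big(\chi'(u(x))+C\min\{1,R(x)+Lr\}\big)\,|v(x)-v(y)| .
$$

Integrate against an optimal plan $\pi$ and use (2.1) and (5.6). With $W=W(\rho,\nu)$,
$$
\begin{aligned}
E_k(\rho)-E_k(\nu)\le{}&C\Big(r^2\|\nabla z\|^2+\frac{W^2}{r^2}\Big)+\int\chi'(u(x))|v(x)-v(y)|\,d\pi\\
&+CLW\,\|\min\{1,R+Lr\}\|_{L^2(\rho)} .
\end{aligned} \tag{5.7}
$$

If $0<W\le r_1^2$, take $v=0$ and $r^2=W/(1+\sqrt{F(\rho)})$ to get (5.4). For larger $W$, (5.4) holds because $E_k$ is bounded.

For (5.5), use Lemma 1 to choose $v$ with $\|\nabla z\|\le\varepsilon$ and $\|\operatorname{lip}v\|\le\|\nabla u\|+\varepsilon$. Take $r^2=W/\varepsilon$ and let $W\to0$. The last norm in (5.7) tends to $0$, since $R\to0$ in $L^2(m)$ and $\rho\ll m$. By Lemma 2, the upper limit in (5.5) is at most
$$
2C\varepsilon+\|u\chi'(u)\operatorname{lip}v\|\le2C\varepsilon+2\|\nabla u\|+2\varepsilon .
$$
Let $\varepsilon\to0$. ∎

**Proof of Theorem B(1).** Lower semicontinuity of $F$ is Lemma 1(b). For (II), reparametrize the curve by arc length on $[0,\ell]$; the case $\ell=0$ is trivial. Then $\sqrt{F(\rho_s)}$ is integrable. Hence $S=\{s:\rho_s\ll m\}$ has full measure.

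On $S$ put $e(s)=E_k(\rho_s)$ and $g(s)=C(1+\sqrt{F(\rho_s)})$. By (5.4),
$$
e(s)-e(t)\le g(s)|s-t|\qquad(s,t\in S,\ s\ne t). \tag{5.8}
$$
In particular $|e(s)-e(t)|\le(g(s)+g(t))|s-t|$ with $g\in L^1$. By [AGS1, Lemma 1.2.6], this implies that $e$ agrees a.e. with an absolutely continuous function $\tilde e$.

In fact $e=\tilde e$ on all of $S$. Lower semicontinuity gives $e\le\tilde e$. For the converse, fix $t\in S$. Since $g$ is integrable and $1/|s-t|$ is not, there are $s_j\to t$ with $e(s_j)=\tilde e(s_j)$ and $g(s_j)|s_j-t|\to0$. Then (5.8) gives $\tilde e(t)\le e(t)$.

By (5.5), $|\tilde e'(s)|\le\sqrt{F(\rho_s)}$ a.e. Therefore
$$
|E_k(\rho_t)-E_k(\rho_s)|\le\int_s^t\sqrt{F(\rho_\tau)}\,d\tau\qquad(s\le t\text{ in }S).
$$
This bound does not depend on $k$. The entropy is finite at one point of $S$, so by (5.1) it is bounded on $S$ and satisfies the same inequality there. By lower semicontinuity it is finite on $[0,\ell]$. Thus $S=[0,\ell]$, and (II) follows. ∎

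**Proof of Theorem B(3).** Here $m$ is finite. Choose $k$ with $|\log f|\le k$. The function $s\log s-s-\beta_k(s)$ has derivative $\log s-T_k(\log s)$, so it attains its minimum throughout $[e^{-k},e^k]$. Hence, for $\rho=fm$ and $\nu\ll m$,
$$
\operatorname{Ent}(\rho)-\operatorname{Ent}(\nu)\le E_k(\rho)-E_k(\nu).
$$
Apply (5.5) and (S2). ∎

## 6. The heat flow

**Proof of Theorem B(2).** *Existence.* Let $\rho_0=f_0m$ have finite entropy, and put $\rho_t=(H_tf_0)m$. Let $\rho^j_t$ be the heat flow from the normalization of $\min(f_0,j)m$. Then $\operatorname{Ent}(\rho_0^j)\to\operatorname{Ent}(\rho_0)$. By (S3), $\rho^j_t\to\rho_t$ in total variation, and $\rho_t^j\le2\rho_t$ for large $j$.

Each $\rho^j$ satisfies (1.1) with $G=F$. By (S2),
$$
\operatorname{Ent}(\rho^j_T)\ge-C-2c_0T\int_0^T|\dot\rho^j_t|^2dt .
$$
For $T\le1/(8c_0)$, these two inequalities bound the actions, and hence the second moments, uniformly in $j$. So $\rho_t\in\mathcal P_2$ for $t\le T$, and the domination gives $W(\rho_t^j,\rho_t)\to0$. All terms on the left of (1.1) are lower semicontinuous, so (1.1) passes to the limit. The semigroup property extends it to all $T$. The reverse inequality follows from (II) and Young's inequality.

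*Uniqueness.* We use Gigli's argument [G]. Let $\rho^1,\rho^2$ satisfy (1.1) with $G=F$ and the same initial datum, and put $\sigma=(\rho^1+\rho^2)/2$. Both $F$ and the squared metric speed are convex. By (II),
$$
\begin{aligned}
\operatorname{Ent}(\rho_0)&\le\operatorname{Ent}(\sigma_T)+\frac12\int_0^T\big(|\dot\sigma_t|^2+F(\sigma_t)\big)dt\\
&\le\operatorname{Ent}(\rho_0)+\operatorname{Ent}(\sigma_T)-\frac{\operatorname{Ent}(\rho^1_T)+\operatorname{Ent}(\rho^2_T)}2 .
\end{aligned}
$$
Strict convexity of the entropy forces $\rho^1_T=\rho^2_T$. ∎

**Proof of Theorem A.** Sections 3 and 4 give (1.2), (1.3) and (I). Since (D) implies (M), Theorem B applies. Combined with (I), it gives (II), (III) and lower semicontinuity of the slope. ∎

## 7. Sticky-reflecting diffusion

Let $\delta(x)=\operatorname{dist}(x,\Gamma)$, and let $P$ be the nearest-point projection onto $\Gamma$, defined near $\Gamma$. For $a\ge1$ we have $a^{-1/2}|x-y|\le d_a(x,y)\le C|x-y|$.

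**Lemma 4.** *For $a\ge1$, the space $(\overline\Omega,d_a,m)$ satisfies (M) and (P). Moreover $W^{1,2}=\mathcal V$ and $|\nabla u|^2=A|Du|^2$. For $a=1$ the same holds with the Euclidean distance.*

*Proof.* Condition (M) follows from the comparison with the Euclidean distance. For Lipschitz $v$ we have $(\operatorname{lip}v)^2\ge A|Dv|^2$ a.e. By (S1) and weak compactness in $\mathcal V$, it follows that $W^{1,2}\subset\mathcal V$ and $|\nabla u|^2\ge A|Du|^2$.

Conversely, let $u\in\mathcal V$. Let $\zeta$ be a cutoff with small support, equal to $1$ near $0$. Then $u-\zeta(\delta)\,u|_\Gamma\circ P$ belongs to $H^1_0(\Omega)$. Approximate this difference by functions in $C_c^\infty(\Omega)$, and $u|_\Gamma$ by functions in $C^\infty(\Gamma)$. This shows that smooth functions $v$ with $\partial_\nu v=0$ are dense in $\mathcal V$.

For such $v$, on $\Gamma$ we have $\operatorname{lip}v\le\sqrt a\,|Dv|$, because $d_a\ge a^{-1/2}|x-y|$. In $\Omega$ we have $\operatorname{lip}v=|Dv|$. Hence $\|\nabla u\|^2\le Q(u)$, and the gradients agree.

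It suffices to check (P) on small Euclidean balls. For balls missing $\Gamma$ it is the usual Poincaré inequality. Any other small ball lies, after flattening the boundary, in a box $[0,s)\times U$ of comparable size. Let $c$ be the mean of $v$ on the face $U$. Then
$$
\int_U|v(0,\cdot)-c|^2\le Cs^2\int_U|Dv(0,\cdot)|^2,
$$
$$
\int_{(0,s)\times U}|v-c|^2\le2s^2\int_{(0,s)\times U}|\partial_1v|^2+2s\int_U|v(0,\cdot)-c|^2 .
$$
For $s\le1$ these two estimates give (P). ∎

So $F=\mathcal D_a$, the heat flow is the semigroup of $Q$, and Theorem B applies.

**Proof of Theorem C(1).** By Theorem B and (S2), it only remains to show that $|\partial\operatorname{Ent}|^2=F$ along the solution for $t>0$. By Theorem B(3), it suffices to bound the solution above and away from zero at each positive time.

The Sobolev inequalities on $\Omega$ and $\Gamma$ give $\|u\|_{L^q}^2\le C(Q(u)+\|u\|^2)$ for some $q>2$. Hence $H_t:L^1\to L^\infty$ is bounded for every $t>0$ [Da, §2.4]. This is the upper bound.

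For the lower bound we use Nash's argument [N]. Let $\bar m=m/m(X)$, and let $g_t$ be the density of the solution with respect to $\bar m$. Starting from a positive time, we may assume $g_t\le M$. Then $\bar m(g_t\ge\frac12)\ge1/(2M)$.

For $0<\varepsilon\le1$ put $J(t)=\int\log(g_t+\varepsilon)\,d\bar m$. The form $Q$ has a spectral gap, because $\mathcal V$ embeds compactly in $L^2$ and $Q$ vanishes only on constants. Thus
$$
J'=\frac{Q(\log(g_t+\varepsilon))}{m(X)}\ge c\int\big(\log(g_t+\varepsilon)-J\big)^2d\bar m .
$$
So $J$ is nondecreasing. Restricting the integral to $\{g_t\ge\frac12\}$ shows that $J'\ge c'J^2$ whenever $J\le-2$. It follows that $J(t)\ge-\max\{2,1/(c't)\}$, uniformly in $\varepsilon$.

Hence $\log(g_t+\varepsilon)$ is bounded in $L^1$ uniformly in $\varepsilon$. Jensen's inequality and the $L^1\to L^\infty$ bound give
$$
\log(g_{2t}+\varepsilon)\ge H_t\log(g_t+\varepsilon)\ge-C_t .
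$$
Let $\varepsilon\to0$. ∎

**Proof of Theorem C(2).** The first assertion is Theorem B(3). The functional $\mathcal D_a$ is lower semicontinuous and lies below $|\partial\operatorname{Ent}|^2$. Truncating $\sqrt f$ to $[1/j,j]$ and normalizing gives measures $\rho_j\to fm$ with
$$
\limsup_j|\partial\operatorname{Ent}|^2(\rho_j)=\limsup_j\mathcal D_a(\rho_j)\le\mathcal D_a(fm).
$$
This identifies the envelope. ∎

**Proof of Theorem C(3).** Choose a probability density $f$ that is smooth and positive in $\Omega$, vanishes on $\Gamma$, and near $\Gamma$ equals
$$
f=c\,\delta\,\big(\log(1/\delta)\big)^{-3/2}.
$$
Then $f\in C^1(\overline\Omega)$. Near $\Gamma$, $|Df|^2/f$ is comparable to $\delta^{-1}(\log(1/\delta))^{-3/2}$, which is integrable. So $\sqrt f|_\Omega\in H_0^1(\Omega)$, and $\rho=fm$ has $\mathcal D_a(\rho)<\infty$.

Obtain $\nu_r$ from $\rho$ by projecting the layer $\{\delta<r\}$ onto $\Gamma$. The mass moved satisfies
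$$
M_r\asymp r^2\big(\log(1/r)\big)^{-3/2},\qquad W(\rho,\nu_r)\le r\sqrt{M_r}.
$$
The layer has volume at most $Cr$, so by Jensen's inequality it contributes at least $M_r\log(M_r/(Cr))$ to $\operatorname{Ent}(\rho)$. The new boundary density is at most $CM_r$, so it contributes at most $M_r\log(CM_r)$ to $\operatorname{Ent}(\nu_r)$. Therefore, as $r\to0$,
$$
\frac{\operatorname{Ent}(\rho)-\operatorname{Ent}(\nu_r)}{W(\rho,\nu_r)}\ge\frac{\sqrt{M_r}}r\Big(\log\frac1r-C\Big)\asymp\Big(\log\frac1r\Big)^{1/4}\longrightarrow\infty .
$$
So the slope is infinite. ∎

**Proof of Theorem C(4).** Give $\overline\Omega$ the Euclidean distance. Then $F=\mathcal D_1$, which is comparable to $\mathcal D_a$. We first show that for $0\le u\in\mathcal V$,
$$
2Du\ \text{ lies in the }L^2(m)\text{-closure of }\ \{uD\phi:\phi\in C^1(\overline\Omega)\}. \tag{7.1}
$$

Choose the partition $\{\theta_i\}$ smooth, and put $\psi_r=\sum_i\theta_i\chi(u_{B_i})$, with $\chi$ as in §5. As in (2.2), and using (5.2),
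$$
|\psi_r-\chi(u)|\le CR_r[u],\qquad(1+u)|D\psi_r|\le CR_r[u]/r .
$$
By (2.1), $\psi_r\rightharpoonup\chi(u)$ in $\mathcal V$ as $r\to0$, and $uD\psi_r$ is bounded in $L^2$. Testing on the sets $\{u\le M\}$ shows that $uD\psi_r\rightharpoonup u\chi'(u)Du$. As $k\to\infty$, the latter field tends to $2Du$ in $L^2$. Closed subspaces are weakly closed, so (7.1) follows.

The curve $\rho_t=u_t^2m$ has square-integrable metric speed by [AGS1, Theorem 8.3.1]. For $\phi\in C^1(\overline\Omega)$, the measure $e^\phi m$ also satisfies (P). Applying (II) with this reference measure shows that the entropy is absolutely continuous along the curve and that, for a.e. $t$,
$$
\Big|\frac d{dt}\operatorname{Ent}(\rho_t)-\int D\phi\cdot\mathbf v_t\,d\rho_t\Big|\le\|2Du_t-u_tD\phi\|\,|\dot\rho_t| .
$$
Using a countable dense set of $\phi$, we may take the exceptional set of times independent of $\phi$. By (7.1),
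$$
\frac d{dt}\operatorname{Ent}(\rho_t)=\int2u_tDu_t\cdot\mathbf v_t\,dm=\int D\log f_t\cdot\mathbf v_t\,d\rho_t .
$$
Integrating in time and completing the square gives (1.5). ∎

The proof of (7.1) applies equally to a compact Riemannian manifold with boundary. There it shows that $\nabla\log f$ is an $L^2(fm)$-limit of gradients of $C^1$ functions whenever the Fisher information is finite, as conjectured in [CFM, §2].

## 8. The exponent 2 is sharp

Enumerate the rationals as $(q_j)$ and let $\sigma=\sum_j2^{-j}\delta_{q_j}$. On $\mathbb R$ take $m=w\,dx$, where $w=1/\mathcal M\sigma$ and $\mathcal M$ is the Hardy–Littlewood maximal operator.

By [CR], $(\mathcal M\sigma)^\alpha\in A_1$ for $0<\alpha<1$. Hence $w\in A_p$ for every $p>2$. So $m$ is doubling and supports a $p$-Poincaré inequality for every $p>2$ [FKS].

On the other hand, $w(x)\le2^{j+1}|x-q_j|$, so $1/w$ is not integrable on any interval. Thus Lipschitz functions can pass from $0$ to $1$ across any interval with arbitrarily small energy $\int|v'|^2w\,dx$. Step functions therefore have zero relaxed gradient. By lower semicontinuity, so does every function in $L^2(m)$. Hence $F=0$ at every absolutely continuous measure.

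Let $\rho_t$ be Lebesgue measure on $[t,t+1]$. This curve has unit speed, and
$$
\operatorname{Ent}(\rho_t)=-\int_t^{t+1}\log w\,dx
$$
is finite and locally absolutely continuous. It is not constant: otherwise $\mathcal M\sigma$ would be periodic, contradicting the weak $(1,1)$ inequality. So (II) fails. The slope is positive wherever the derivative is nonzero, so (I) fails too.
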